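# Random groups are measure equivalence superrigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a random group with a sufficiently large fixed number of relators, or at a sufficiently small positive density. We prove that every countable group measure equivalent to $G$ is, modulo a finite kernel, a finite-index subgroup of $G$. For any fixed number of relators, including one, we prove that every isomorphism between finite-index subgroups of two generic groups comes from a relabelling of the generators. Both results follow from a deterministic theorem about small cancellation presentations with equidistributed relators.

## 1. Introduction

Fix $m\ge2$ and put $K=2m-1$. A *random group* is $G=\langle a_1,\dots,a_m\mid r_1,\dots,r_n\rangle$, where the $r_i$ are independent uniform cyclically reduced words of length $\ell$ (or of length at most $\ell$), and $\ell\to\infty$. Constant $n$ gives the few-relator model. Taking $n=\lfloor K^{d\ell}\rfloor$ gives Gromov's model at density $d$ [Gr]. A *relabelling* is an isomorphism induced by permuting and inverting generators which matches the relators up to order, inversion and cyclic permutation.

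A *coupling* of countable groups $G,G'$ is a nonzero standard measure space with commuting measure-preserving actions of $G$ and $G'$, each having a fundamental domain of finite measure. The groups are *measure equivalent* if a coupling exists [Gr]. Examples are commensurable groups and lattices in a common locally compact group. A coupling is *integrable* if its two cocycles can be chosen to have integrable word length. A self-coupling of $G$ is *taut* if it has an essentially unique measurable $G\times G$-equivariant map to $G$ [BFS].

### Previous results

Kapovich and Schupp [KS] proved that a generic few-relator group has one Nielsen class of generating $m$-tuples. Kapovich, Schupp and Shpilrain [KSS] deduced an analogue of Mostow rigidity: generic one-relator groups are isomorphic only if they differ by a relabelling. Kapovich [Ka] recently extended this to every fixed $n$. These theorems concern isomorphisms of the whole group. Conformal dimension distinguishes some random groups with different parameters up to quasi-isometry [Ma]. To my knowledge, it was not known that two random groups with the same parameters are incommensurable.

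Measure equivalence rigidity is known, for example, for higher-rank lattices [Fu], mapping class groups [Ki], $\mathrm{Out}(F_N)$ with $N\ge3$ [GH], and many Higman groups [HH]. For rank-one lattices, the known theorems assume integrability [BFS]. I know of no earlier example of an infinite hyperbolic group that is measure equivalence superrigid.

### New results

There are constants $n_0$ and $d_0>0$, depending only on $m$, for which the following hold.

**Theorem A.** *Suppose $n_0\le n\le K^{d_0\ell}$. With probability tending to $1$, every self-coupling of the random group $G$ is taut, and every countable group measure equivalent to $G$ has a homomorphism to $G$ with finite kernel and finite-index image.*

**Theorem B.** *Suppose $1\le n\le K^{d_0\ell}$. There is a set of presentations, of probability tending to $1$, such that any groups $G,G'$ presented in this set satisfy the following.*

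1. *Every isomorphism between finite-index subgroups of $G$ and $G'$ is the restriction of a relabelling composed with an inner automorphism. In particular, the abstract commensurator of $G$ is $G$.*
2. *Every integrable self-coupling of $G$ is taut.*
3. *If $n\ge n_0$, then $G$ and $G'$ are measure equivalent only if they differ by a relabelling.*

Thus two independent random groups are, with probability tending to $1$, incommensurable. For $n\ge n_0$ they are not even measure equivalent.

**Corollary C.** *Let $G$ be as in Theorem A. Let $G\curvearrowright Z$ be a free probability-preserving action in which every finite-index subgroup is ergodic. If $\Lambda\curvearrowright Z'$ is any free ergodic probability-preserving action with $L^\infty(Z)\rtimes G\cong L^\infty(Z')\rtimes\Lambda$, then $\Lambda\cong G$ and the actions are conjugate.*

The constants are not optimized. We make no claim about quasi-isometries or larger densities.

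### The deterministic theorem

For a reduced word $w$, let $N(w)$ be its number of occurrences in the $2n$ cyclic words $r_i^{\pm1}$. Let $s$ be an integer with $1/\varepsilon\le s\le\varepsilon\ell$. Call the presentation *$(\varepsilon,\ell,s,D)$-uniform* if:

- **(U1)** $0.9\ell\le|r_i|\le\ell$ for all $i$;
- **(U2)** $N(w)\le1$ whenever $|w|=10s$;
- **(U3)** $(1-\varepsilon)DK^{1-|w|}\le N(w)\le(1+\varepsilon)DK^{1-|w|}$ whenever $1\le|w|\le s$.

Summing (U3) over letters gives $D\ge n\ell/2m$ for small $\varepsilon$.

**Theorem D.** *There are $\varepsilon>0$ and $C_0$, depending only on $m$, with the following property. Let $X,Y$ be the Cayley complexes of $(\varepsilon,\ell,s,D)$-uniform presentations of $G,G'$, and let $\Omega$ be a coupling of $G$ and $G'$. Assume that $\Omega$ is integrable or that $D\ge C_0\ell$. Then there is a measurable family of graph isomorphisms $\psi_\omega:X^{(1)}\to Y^{(1)}$ with $\psi_{(g,g')\omega}=g'\psi_\omega g^{-1}$ almost everywhere.*

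The proof uses the coupling to attach to each face of $Y$ a compactly supported cohomology class of $X$. We choose representatives of least support. A counting argument then shows that they match faces with faces and edges with edges.

The minimization is a cohomological relative of the Arzhantseva–Ol'shanskii method [AO] used in [KS]. Recognizing edges as smallest cuts is inspired by line patterns in free groups [CM]. Lemma 5 is a form of coboundary expansion [LM]. To remove integrability we use Mineyev's bicombing [Mi], von Neumann dimension in the spirit of [Ga], and a branching construction modelled on round trees [Gr, Ma].

## 2. Geometry of uniform presentations

We first choose a large integer $t$, depending on $m$, and then a small $\varepsilon$, depending on $m$ and $t$. In Sections 2–5, $o(1)$ denotes a quantity that these choices make arbitrarily small. Put
$$P=10s,\qquad \rho=20P.$$
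We may assume that $1/s$, $\rho/\ell$ and $\rho/D$ are smaller than any prescribed positive function of $t$.

Unless stated otherwise, chains and cochains are rational and finitely supported. In particular, a *coboundary* is $\delta$ of a finitely supported cochain. We write $|c|$ for the **cardinality of the support** of $c$. A cochain is *minimal* if adding a coboundary cannot decrease this number.

A uniform presentation is $C'(1/6)$ and has no proper powers. We use the following standard consequences [LS, MW, GS]. The group is torsion-free and hyperbolic, and $X$ is contractible. Each face, which we identify with its boundary, is an embedded convex cycle. Two distinct faces that meet do so in a path of length at most $P$.

A path labelled $w$ lies on exactly $N(w)$ faces, so each edge lies on at most $2D$ faces. Moreover:

**(2.1)** *Two distinct edges lie on at most $(1+\varepsilon)D/K\le0.34D$ common faces. If they are not adjacent, they lie on at most $(1+\varepsilon)D/K^2$.*

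Indeed, if they lie on two common faces, they span a geodesic of length at most $P$. By convexity this geodesic lies on every face containing both edges.

**Lemma 1.** *Let $x,x'$ be vertices of a face $\sigma$ nearest to vertices $y,y'$ respectively. If $k=d(x,x')>2P$, then every geodesic $q$ from $y$ to $y'$ contains an arc of $\sigma$ of length at least $k-2P$.*

*Proof.* Let $p$ consist of a geodesic from $y$ to $x$, a shortest arc $\zeta\subset\sigma$ from $x$ to $x'$, and a geodesic from $x'$ to $y'$. This path is reduced. A subpath of $p$ or $q$ lying on a face $\tau$ has length at most $|\tau|/2+P$.

By [MW, Theorem 9.4], a reduced diagram for $pq^{-1}$ is a single cell, is a ladder, or has at least three spurs or shells. Here a shell has an outer path omitting at most three pieces. Every spur or shell must contain one of the two corners $y,y'$ in the interior of its outer path. So the diagram is a ladder, possibly with one cell, with sides $p$ and $q$. Each of its faces is bounded by a subpath of $p$, a subpath of $q$, and two rungs of length at most $P$.

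If a ladder face along $\zeta$ maps to $\sigma$, its side on $q$ has length at least $|\sigma|-k-2P\ge k-2P$. Otherwise, each ladder face along $\zeta$ has a side on $p$ longer than $P$, of which at most $P$ edges lie in $\zeta$. That side therefore extends past an end of $\zeta$. Hence the middle $k-2P$ edges of $\zeta$ lie on no face of the ladder, and so lie on $q$. ∎

Given a base vertex $b$, choose on each face $\sigma$ a vertex $x_\sigma$ nearest to $b$. Let $I_\sigma\subset\sigma$ be the arc of length $\rho$ centred at $x_\sigma$. Its edges are *inner* on $\sigma$, and the other edges of $\sigma$ are *outer*.

**Lemma 2.** *Let $\sigma\ne\sigma'$ be faces.*

(a) *The vertices of $\sigma$ that are nearest to some vertex of $\sigma'$ form a set of diameter at most $3P$.*

(b) *If $y\in\sigma$ satisfies $d(y,\sigma')\le h$ and $d(y,x_\sigma)>2h+5P$, then $d(b,\sigma)<d(b,\sigma')$. In particular, outer edges of distinct faces are more than $2P$ apart.*

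(c) *Every $2$-chain $z$ satisfies $|\partial z|\ge0.8\ell|z|$ and $\|\partial z\|_1\ge0.8\ell\|z\|_1$.*

*Proof.* For (a), apply Lemma 1 to a geodesic in $\sigma'$.

For (b), some vertex of $\sigma'$ has a nearest vertex on $\sigma$ within $2h$ of $y$. By (a), a vertex of $\sigma$ nearest to $x_{\sigma'}$ is more than $2P$ from $x_\sigma$. By Lemma 1, a geodesic from $b$ to $x_{\sigma'}$ contains an edge of $\sigma$, which gives the inequality. For the last assertion take $h=2P$ and use symmetry.

For (c), sum over the outer edges of the faces in the support of $z$. These edges are distinct. Each face supplies at least $0.9\ell-\rho$ of them and affects at most $\rho$ others. ∎

By (c), the girth is at least $0.9\ell$, and the faces are the only cycles of length at most $\ell$. So graph isomorphisms preserve faces. The girth bound also shows that $G$ is nonabelian, hence non-elementary.

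**Lemma 3.** *Deleting one outer edge from every face leaves a spanning tree. If these edges are chosen uniformly at random, each edge is deleted with probability at most $2/\ell$.*

*Proof.* A cycle bounds a nonzero $2$-chain. Take a face $\sigma$ in its support with $d(b,\sigma)$ maximal. By Lemma 2(b), all outer edges of $\sigma$ lie on the cycle, so no cycle survives.

The deleted edges on a face $\sigma$, other than its own, come from faces strictly closer to $b$. By induction on this distance, the endpoints of each deleted edge remain connected. The probability bound holds because an edge is outer on at most one face. ∎

We root these trees at $b$. A path *ascends* if it moves away from the root in the tree, and *descends* if it moves towards it. A reduced path in the tree has a unique lowest vertex and ascends on both sides of it. By (U3):

**(2.2)** *At most $2DK^{-t}$ faces contain the descending path of length $t+1$ that starts with a given edge.*

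Given a set $S$ of edges, call a face $\sigma$ *$S$-spread* if $S\cap\sigma$ is not contained in an arc of length $2t$.

**Lemma 4.** *For finite $S$, the number of pairs $(\sigma,e)$ with $\sigma$ an $S$-spread face and $e\in S\cap\sigma$ is $o(1)D|S|$.*

*Proof.* Faces having an outer edge in $S$ account for at most $(1+\rho)|S|$ pairs. By Lemma 3, we can choose the tree so that the faces whose inner arc is not in the tree account for at most $(2\rho/\ell)\cdot2D|S|$ pairs.

On any other spread face, some edge of $S$ is not among the first $t$ edges on either side of the lowest vertex of $I_\sigma$. By (2.2) there are at most $2DK^{-t}|S|$ such pairs. Each of these faces has at most $2t$ further pairs. ∎

## 3. Expansion of minimal cochains

Let $S$ be a finite set of edges. Join two of its edges if they lie on a common reduced path of length at most $2t$. The resulting connected components are the *clusters* of $S$.

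**Lemma 5.** *Let $a$ be a minimal $1$-cochain. Let $n_1,n_2,n_3$ count the edges of its support lying in clusters of size $1$, size $2$, and size at least $3$. Then*
$$|\delta a|\ge D\left(n_1+\tfrac23n_2+\tfrac12n_3\right)-o(1)D|a|.$$
*In particular, $|\delta a|\ge D|a|/3$.*

*Proof.* Put $S=\operatorname{supp}a$. Every restriction of a minimal cochain is minimal. We first prove
$$|\delta a|\ge(\tfrac12-o(1))D|a|.\tag{3.1}$$
Take the base vertex far from $S$. By Lemma 3, we can choose the tree so that only $o(1)|S|$ edges of $S$ are within $10t$ of a deleted edge. Removing them from $S$ changes $|\delta a|$ by $o(1)D|S|$, so we may assume there are none. Every vertex near $S$ then has $K$ children.

Let each vertex with children pick one, independently and uniformly. Let $\hat v$ be the vertex reached from $v$ by following $t$ picks, stopping early at a leaf. Let $h(v)$ be the sum of $a$ along this path, and put $a'=a+\delta h$. On an edge $(v,w)$, the value of $a'$ is the sum of $a$ along $\hat v\to v\to w\to\hat w$. It can be nonzero only near $S$, where we may suppose that $w$ is a child of $v$.

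If $v$ picks $w$, this path reduces to one edge. A given edge arises in this way with probability $K^{-t-1}$. Otherwise it is a *V-path*: a reduced tree path whose two ascending legs have lengths $t$ and $t+1$. A given V-path meeting $S$ arises with probability $K^{-2t}$ and lies on at least $(1-\varepsilon)DK^{-2t}$ faces. By minimality,
$$|S|\le\mathbb E|a'|\le K^{-t}|S|+\frac{M}{(1-\varepsilon)D},$$
where $M$ counts pairs $(\beta,\sigma)$ with $\beta\subset\sigma$ a V-path and $a(\beta)\ne0$.

Each edge of a face lies in at most two V-paths in that face. So spread faces contribute $o(1)D|S|$ to $M$, by Lemma 4. On a non-spread face $\sigma$, the set $S\cap\sigma$ and all V-paths meeting it lie in one arc of the tree. Such a face contributes at most $2$. If it contributes and $\delta a(\sigma)=0$, then it has an edge of $S$ outside $\beta$. By (2.2), there are at most $2DK^{-t}|S|$ such faces. Thus $M\le2|\delta a|+o(1)D|S|$, which proves (3.1).

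Now apply (3.1) to the restriction of $a$ to the clusters of size at least $3$. The restriction to a cluster of size $1$ has coboundary of size at least $(1-\varepsilon)D$. For a cluster of size $2$, this size is at least $(\frac43-3\varepsilon)D$, by (2.1). A non-spread face meets at most one cluster. By Lemma 4, these contributions therefore add up to an error of $o(1)D|S|$. ∎

## 4. The rigidity argument

Let $X,Y,\Omega$ be as in Theorem D; integrability and the bound $D\ge C_0\ell$ are not used in this section. We write $e,\sigma$ for edges and faces of $X$, and $f,\tau$ for those of $Y$. Orient all cells invariantly. Families indexed by $\omega\in\Omega$ are always measurable and $G\times G'$-equivariant, and we suppress $\omega$.

**Mass.** Let $\mathcal Z$ be an invariant set of nonempty tuples of cells or paths of $X$ and $Y$. The action of $G\times G'$ on $\Omega\times\mathcal Z$ has a measurable fundamental domain. The *mass* of a nonnegative invariant function is its integral over that domain, using counting measure on $\mathcal Z$. The mass of a set is that of its indicator.

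By Fubini, summing a function over some of the coordinates of a tuple preserves its mass. This is the mass transport principle, and it lets us double count as in a finite set. The set of all cells of $X$ has finite mass, and likewise for $Y$. A set of pairs of finite mass has finite rows and columns almost everywhere. Choices among countably many options can be made equivariantly, by making them on a fundamental domain.

**Proposition 6.** *Let $(c_\tau)$ be a family of $2$-cochains on $X$, indexed by the faces of $Y$. Suppose that:*

1. *the function $\tau\mapsto|c_\tau|$ has finite mass;*
2. *$\sum_\tau[\tau:f]\,c_\tau$ is a coboundary for each edge $f$, where $[\tau:f]$ is the incidence number;*
3. *for almost every $\omega$, some $c_\tau$ is not a coboundary.*

*Then the conclusion of Theorem D holds.*

*Proof.* Replace each $c_\tau$ by a minimal representative, and choose minimal $1$-cochains $a_f$ with
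$$\delta a_f=\sum_\tau[\tau:f]\,c_\tau.\tag{4.1}$$
Put
$$\mathcal A=\{(e,f):a_f(e)\ne0\},\qquad \mathcal C=\{(\sigma,\tau):c_\tau(\sigma)\ne0\}.$$
Both sets have finite mass, the first by Lemma 5. Call their elements *nodes*. Write $\mathcal A(e),\mathcal C(\sigma)$ for their rows and $\mathcal A(f),\mathcal C(\tau)$ for their columns. Thus $\mathcal A(f)=\operatorname{supp}a_f$ and $\mathcal C(\tau)=\operatorname{supp}c_\tau$.

A node is *simple* if it is alone in both its row and its column, and *bad* otherwise. A row or column containing a bad node consists of bad nodes. Let $\alpha$ and $\gamma$ be the masses of the bad nodes of $\mathcal A$ and $\mathcal C$. We shall prove $\alpha\le o(1)\alpha$, and hence $\alpha=0$. Call a set *negligible* if its mass is at most $o(1)D\alpha$. We repeatedly use:

**(4.2)** *The tuples $(\sigma,e,f)$ with $(e,f)$ bad and $e\in\sigma$ have mass at most $2D\alpha$.*

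For each cell of either complex, choose a base vertex in the other complex. The terms *$\sigma$-outer*, *$\tau$-inner*, and so on refer to the base vertex of the indicated cell.

### Step 1. We have $\ell\gamma\le21D\alpha$

Suppose $|\mathcal C(\sigma)|=k\ge2$. By (4.1) and Lemma 2(c), at least $0.8k\ell$ edges $f$ satisfy $\delta a_f(\sigma)\ne0$. Each forms a node with an edge of $\sigma$. At most $\ell$ of these nodes are simple, so at least $0.3k\ell$ are bad. By (4.2), the nodes of $\mathcal C$ in rows of size at least $2$ have mass at most $7D\alpha/\ell$.

Next fix $\tau$, and suppose that exactly $k\ge2$ faces $\sigma$ have $\mathcal C(\sigma)=\{\tau\}$. For each such $\sigma$ and each $f\in\tau$, there is a node $(e,f)$ with $e\in\sigma$. Consider the pairs $(\sigma,f)$ for which this node is simple. At most $\ell$ of them have $e$ $\tau$-outer on $\sigma$, and at most $k\rho$ have $e$ $\tau$-inner. So again at least $0.3k\ell$ pairs give bad nodes. Since $\sigma$ determines $\tau$, these nodes $(\sigma,\tau)$ have mass at most $7D\alpha/\ell$.

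Each column contains at most one remaining bad node, and in that case it also contains a node of the first kind. This proves the bound. Consequently, every set of mass $o(1)\ell\gamma$ is negligible.

### Step 2. A single edge rarely covers much of a face

Let $w(e,\tau)$ be the number of bad nodes $(e,f)$ with $f\in\tau$. If $w(e,\tau)\ge2\rho$, at least half of these edges $f$ are $e$-outer on $\tau$, and for those $(e,f)$ determines $\tau$. So the restriction of $w$ to $\{w\ge2\rho\}$ has mass at most $2\alpha$. Hence there is
$$W\in\{t^4\rho,t^6\rho,\dots,t^{2t+2}\rho\}$$
such that the restriction of $w$ to $\{W/t^2\le w<W\}$ has mass at most $2\alpha/t$. Note that $\rho=o(1)W$ and $tW=o(1)\ell$. Call $(e,\tau)$ *wide* if $w(e,\tau)\ge W$. Then:

**(4.3)** *The tuples $(e,\tau,\sigma)$ with $(e,\tau)$ wide and $e\in\sigma$ have mass at most $4D\alpha/W$.*

From now on a *triple* means $(\sigma,\tau,f)$ with $f\in\tau$. It is *wide* if $(e,\tau)$ is wide for some $e\in\sigma\cap\mathcal A(f)$. We claim that **the wide triples with $(\sigma,\tau)\in\mathcal C$ are negligible**.

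Call a wide triple *clean* if $(e,\tau)$ is wide for every $e\in\sigma\cap\mathcal A(f)$, and no face of $\mathcal C(\sigma)\setminus\{\tau\}$ contains $f$. An unclean wide triple, with $e$ witnessing its wideness, falls into one of four cases.

- *The face $\sigma$ is $\mathcal A(f)$-spread.* If $f$ is $e$-outer on $\tau$, then $(e,f)$ determines $\tau$, and these triples are negligible by Lemma 4. The others have mass at most $4\rho D\alpha/W$, by (4.3).

- *Some $e'\in\sigma\cap\mathcal A(f)$ has $W/t^2\le w(e',\tau)<W$.* These triples have mass at most $4D\alpha/t$.

- *The face $\sigma$ is not $\mathcal A(f)$-spread, and some $e'\in\sigma\cap\mathcal A(f)$ has $w(e',\tau)<W/t^2$.* Given $(e,\tau,\sigma)$, there are at most $4t$ choices of $e'$ and then at most $W/t^2$ choices of $f$. The mass is at most $16D\alpha/t$.

- *Some $\tau'\in\mathcal C(\sigma)\setminus\{\tau\}$ contains $f$.* The triples with $f$ $\sigma$-inner on $\tau$ have mass at most $4\rho D\alpha/W$. For the others, $(\sigma,f)$ determines $\tau$, and $f$ is $\sigma$-inner on $\tau'$. Their mass is at most $\rho\gamma+4\rho D\alpha/W$, where the two terms account for bad and simple nodes $(\sigma,\tau')$.

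So the unclean wide triples are negligible.

Now fix $\tau$ and $f\in\tau$. Let $u$ be the restriction of $a_f$ to the edges $e$ with $(e,\tau)$ wide. By (4.1), the cochain $c_\tau-[\tau:f]\delta u$ vanishes at $\sigma$ if $(\sigma,\tau,f)$ is clean. It agrees with $c_\tau$ at $\sigma$ if the triple is not wide. Since $c_\tau$ is minimal, the clean triples with $\sigma\in\mathcal C(\tau)$ are no more numerous than the unclean wide triples. This proves the claim.

### Step 3. Inner arcs rarely matter

Call a triple *crowded* if $(\sigma,\tau)\in\mathcal C$, $|\mathcal C(\tau)|\ge2$, and some $e\in\sigma\cap\mathcal A(f)$ is $\tau$-inner on $\sigma$. We claim that **the crowded triples are negligible**.

We may ignore the wide triples. We may also ignore those with $(e,f)$ simple, which have mass at most $\rho\gamma$. For each $\tau$ with $|\mathcal C(\tau)|\ge2$, use its base vertex and Lemma 3 to choose a tree containing $I_\sigma$ for all but a proportion $2\rho/\ell$ of the faces $\sigma\in\mathcal C(\tau)$. The exceptional faces contribute mass at most $2\rho\gamma$.

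Fix $\tau$. For a path $\beta$, let $E(\beta)$ be the set of $f\in\tau$ that form a bad node with some $e\in\beta$ for which $(e,\tau)$ is not wide. We must bound $|E(I_\sigma)|$.

Mark the root of the tree. Moving upwards, mark a vertex as soon as the path $\beta$ to it from its last marked ancestor has $|E(\beta)|\ge W$ or has length $\lfloor s/2\rfloor$. Call these paths *blocks*, and call a block *heavy* if $|E(\beta)|\ge W$. Every block has $|E(\beta)|<2W$. Two blocks that lie on the same face and share an edge coincide.

Suppose $I_\sigma$ lies in the tree. The marked vertices cut its two ascending branches into blocks and at most four other segments, each with $|E|<2W$. At most $\rho/\lfloor s/2\rfloor\le500$ of the blocks are not heavy. At most $2t$ begin less than $t$ from the lowest vertex. Let $h(\sigma,\tau)$ count the remaining blocks. Then
$$|E(I_\sigma)|\le2W\bigl(504+2t+h(\sigma,\tau)\bigr).\tag{4.4}$$

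If $\beta$ is counted by $h(\sigma,\tau)$, then $\sigma$ contains the extension of $\beta$ by $t$ edges towards the root. By (U3), at most a proportion $2K^{-t}$ of all faces containing $\beta$ contain this extension.

Consider all tuples $(\tau,\beta,\sigma')$, where $\beta$ is a heavy block for $\tau$ and $\sigma'$ is any face containing $\beta$. Each gives at least $W-\rho\ge W/2$ bad nodes $(e,f)$ with $e\in\beta$ and $f$ $\sigma'$-outer on $\tau$. The tuple $(\sigma',e,f)$ determines $\tau$, and then $\beta$. By (4.2), the tuples $(\tau,\beta,\sigma')$ have mass at most $4D\alpha/W$.

Thus $h$ has mass at most $8K^{-t}D\alpha/W$. By (4.4), the remaining crowded triples have mass at most $o(1)\ell\gamma+16K^{-t}D\alpha$, as claimed.

### Step 4. Most bad nodes almost match the faces through their two edges

Call a triple *good* if all of the following hold:

- $(\sigma,\tau)\in\mathcal C$, and $(e,f)$ is a bad node for some $e\in\sigma$;
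- the triple is not crowded;
- either $|\mathcal C(\sigma)|=1$, or $f$ is $\sigma$-outer on $\tau$.

Let $g$ be the mass of the good triples. Write $\alpha=\alpha_1+\alpha_2+\alpha_3$, according as $e$ lies in a cluster of $\mathcal A(f)$ of size $1$, size $2$, or size at least $3$.

If the column of $f$ is bad and $\delta a_f(\sigma)\ne0$, then (4.1) provides a triple satisfying the first condition. Step 3 handles the second condition, and the third excludes mass at most $\rho\gamma$. So Lemma 5 gives
$$g\ge D\left(\alpha_1+\tfrac23\alpha_2+\tfrac12\alpha_3\right)-o(1)D\alpha.$$

For an upper bound, fix $(\tau,f)$ and choose an edge of $\sigma\cap\mathcal A(f)$ for each good triple. By Lemma 2(b), the chosen edges are more than $2P$ apart. A cluster of size $2$ contains at most one of them. In a larger cluster, each chosen edge has two other edges of the cluster within distance $4t$, and the resulting sets of three edges are disjoint. Hence
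$$g\le(1+\varepsilon)D\left(\alpha_1+\tfrac12\alpha_2+\tfrac13\alpha_3\right).$$
Comparing the two bounds gives $\alpha_2+\alpha_3\le o(1)\alpha$, and so $g\ge(1-o(1))D\alpha$.

At a bad node $(e,f)$, consider the pairs $(\sigma,\tau)$ with $e\in\sigma$ and $(\sigma,\tau,f)$ good. By Lemma 2(b), each of $\sigma,\tau$ determines the other. Call such a pair a *flag* if, in addition, $\sigma$ is not $\mathcal A(f)$-spread and $\tau$ is not $\mathcal A(e)$-spread. By Lemma 4, applied in $X$ and in $Y$, these extra conditions remove a negligible set.

Thus the flags have mass at least $(1-o(1))D\alpha$, while each node has at most $(1+\varepsilon)D$ flags. Call a bad node *regular* if it has at least $0.95D$ flags. Then **the bad nodes that are not regular have mass at most $o(1)\alpha$**.

### Step 5. There are no bad nodes

Let $k(e)$ be the number of regular nodes in the row of $e$. We show that $(k(e)-1)_+$ has mass at most $o(1)\alpha$.

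Take distinct regular nodes $(e,f_1),(e,f_2)$. Let $y_i$ be the initial vertex of $f_i$, and fix a geodesic from $y_2$ to $y_1$. At least $0.89D$ faces $\sigma$ occur in flags $(\sigma,\tau_1)$ and $(\sigma,\tau_2)$ at the two nodes. The map $\sigma\mapsto\tau_1$ is injective.

By (2.1), at most $0.34D$ of these faces have $\tau_1=\tau_2$. Suppose a vertex of $\tau_1$ nearest to $y_2$ is more than $3P$ from $y_1$. Then Lemma 1 and convexity put the last $t$ edges of our geodesic on $\tau_1$. This happens for at most $2DK^{1-t}$ faces. Discard both kinds of face. At least $D/2$ faces remain.

For each remaining face, call $(\sigma,e,f_1,f_2)$ a *witness*, and give it weight $1/k(e)$. The witnesses with a given $e$ have total weight at least $\frac D2(k(e)-1)_+$.

Now fix $\sigma$ and put $j=|\mathcal C(\sigma)|$. It has witnesses only if $j\ge2$. Those with $k(e)\le j/t$ have total weight at most $\ell j/t$. To count the others, first choose $\tau_1\ne\tau_2$, in at most $j^2$ ways. By Lemma 2(a), there are then at most $\rho$ choices of $f_1$. Since the faces of a flag are not spread, there are at most $2t$ choices of $e$, and then at most $2t$ choices of $f_2$. Each such witness weighs at most $t/j$.

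The total weight at $\sigma$ is therefore at most $(\ell/t+4t^3\rho)j=o(1)\ell j$. By Step 1, $(k(e)-1)_+$ has mass at most $o(1)\alpha$.

The properties of flags used here are symmetric in $X$ and $Y$. So the same estimate holds for columns.

Finally, suppose a row or column of size at least $2$ has $k$ regular nodes and $k'$ other nodes. Its size is at most $2((k-1)_++k')$. Every bad node lies in such a row or column. Hence $\alpha\le o(1)\alpha$. Since $\alpha$ is finite, $\alpha=0$. By Step 1, $\gamma=0$ too.

### Step 6. The isomorphism

For almost every $\omega$, both $\mathcal A$ and $\mathcal C$ are now partial bijections. They are nonempty by hypothesis 3 and (4.1).

Let $(e,f)\in\mathcal A$. By (4.1), every face through $e$ is matched with a face through $f$. This accounts for all but at most $2\varepsilon D$ faces through $f$. If $f'$ is adjacent to $f$, then at least
$$(1-\varepsilon)D/K-2\varepsilon D>(1+\varepsilon)D/K^2$$
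of these matched faces contain $f'$. By (4.1), $f'$ is matched with an edge $e'\ne e$ lying on all their partners. By (2.1), $e'$ is adjacent to $e$.

By connectedness, $\mathcal A$ defines an injection from all edges of $Y$ to edges of $X$ that preserves adjacency. Every edge of either graph has exactly $2K$ neighbours, so this map is onto and its inverse preserves adjacency. The maximal sets of pairwise adjacent edges are the stars of vertices. The map therefore comes from a unique graph isomorphism, which is measurable and equivariant in $\omega$. ∎

## 5. Proof of Theorem D

Choose an equivariant family of vertex maps $F:X^{(0)}\to Y^{(0)}$. Suppose we also choose $1$-chains $Ae$ with $\partial Ae=F\partial e$. Since $Y$ is contractible and two-dimensional, there are unique $2$-chains $C\sigma$ with $\partial C=A\partial$.

Let $c_\tau(\sigma)$ be the coefficient of $\tau$ in $C\sigma$. We regard linear maps as matrices whose rows are indexed by the source cells. The mass of a matrix means the mass of its support. Then:

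**(5.1)** *The cochain $\sum_\tau[\tau:f]c_\tau$ is $\delta$ of the column of $A$ at $f$. This column may have infinite support.*

We shall verify the hypotheses of Proposition 6. In both cases, hypothesis 3 is proved by contradiction, starting as follows. Suppose $C$ has finite mass and hypothesis 3 fails. Restrict $\Omega$ to an invariant set of positive measure on which every $c_\tau$ is a coboundary. Choosing minimal primitives and applying Lemma 5 gives
$$C=H\partial,\qquad H:C_1(X)\to C_2(Y)\text{ of finite mass}.\tag{5.2}$$

### 5.1. Integrable couplings

Integrability allows us to choose $F$ so that the distance between the images of the endpoints of an edge has finite mass. Take $Ae$ to be a geodesic. Then $A$ has finite mass, and so does $C$ by Lemma 2(c). This gives hypotheses 1 and 2.

Assume (5.2). The columns of $A-\partial H$ are finitely supported cocycles. By Lemma 5 they have the form $\delta b_f$, with $b_f$ finitely supported. Since $G$ is nonamenable, $|b_f|\le\mathrm{const}\cdot|\delta b_f|$. Thus $A-\partial H=B\partial$ for a matrix $B:C_0(X)\to C_1(Y)$ of finite mass.

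Applying $\partial$ shows that $(F-\partial B)v$ is independent of the vertex $v$. This chain is nonzero, because its coefficients sum to $1$. So the finite-mass matrix $F-\partial B$ has an infinite column, a contradiction.

### 5.2. Arbitrary couplings

We first show that $C$ can always be given finite mass.

**Lemma 7.** *For any $F$, one can choose $A$ so that $C$ has finite mass.*

*Proof.* Mineyev [Mi, Theorem 10] constructs rational $1$-chains $q(y,y')$ in the Cayley graph of a hyperbolic group, with boundary $y'-y$. They are equivariant, antisymmetric, and supported uniformly close to a geodesic from $y$ to $y'$. Their sums around triangles have uniformly bounded $\ell^1$-norm. Constants in this proof may depend on $Y$.

For $u\in[0,1]$, put
$$R_u(x)=\tfrac12\bigl(\lfloor u+x\rfloor-\lfloor u-x\rfloor\bigr).$$
This function is odd and satisfies $R_u(x+1)=R_u(x)+1$. For uniform $u$, the probability that $R_u(x)\ne R_u(x')$ is at most $2|x-x'|$.

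Write $q(y,y')=p+\partial z$ with $p$ a geodesic, and set $q_u(y,y')=p+\partial R_u(z)$, rounding each coefficient. Changing $p$ changes $z$ by an integral chain, so $q_u$ does not depend on $p$. Hence $q_u$ is equivariant and antisymmetric. The chain $z$ is supported uniformly close to $p$. Indeed, joining vertices to nearest points of $p$ expresses $q-p$ as a combination of loops of bounded length near $p$.

Consider a triangle with geodesic sides $p_i$ and corresponding chains $z_i$, for $i=1,2,3$. Let $z_0$ be the integral filling of $p_1+p_2+p_3$. The filling $z^*=z_0+z_1+z_2+z_3$ of the $q$-triangle has bounded $\ell^1$-norm, by Lemma 2(c). The filling of the $q_u$-triangle is $z_0+\sum_{i=1}^3R_u(z_i)$.

By hyperbolicity, only boundedly many faces lie in the supports of all of $z_1,z_2,z_3$. At any other face $\tau$, say with $z_3(\tau)=0$, the rounded coefficient equals
$$R_u(z_1(\tau))-R_u\bigl(z_1(\tau)-z^*(\tau)\bigr).$$
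It is nonzero with probability at most $2|z^*(\tau)|$. So the expected size of the support of the filling is uniformly bounded.

For $e=(v,w)$, put $Ae=q_u(Fv,Fw)$. Triangulating $\sigma$ bounds $\mathbb E_u|C\sigma|$ uniformly. By Fubini, $C$ has finite mass for some $u$. ∎

The matrix $A$ may still have infinite columns. The next two lemmas deal with this.

**Lemma 8.** *There is $C_0=C_0(m)$ such that, if $D\ge C_0\ell$, every finitely supported $2$-cochain on $X$ that vanishes on all real square-summable $2$-cycles is a coboundary.*

*Proof.* Constants in $O(\cdot)$ depend only on $m$. We construct square-summable fillings of $1$-cycles that stay away from the root.

In Lemma 3, delete from each face $\sigma$ an edge at distance at least $0.44\ell$ from $x_\sigma$. By Lemma 2(b), the deleted edges are more than $\ell/5$ apart. *Height* means distance from the root in the resulting tree.

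Call an oriented edge *outward* if every reduced path of length at most $2\rho$ starting with it ascends in the tree. At each vertex, at most two edges fail to be outward: one leading to the root and one leading to a nearby deleted edge. So at least two are outward. Fix one, $\xi_v$, at each vertex $v$. Let $\phi(\xi)$ be the average, as a $1$-chain, of the reduced paths of length $t$ starting with $\xi$.

A *core* is a reduced path $\kappa$ of length $2$ or $3$ whose two end edges, oriented away from its middle, are outward. Let $[\kappa]$ be the average of the reduced paths $\beta$ that extend $\kappa$ by $t-1$ edges at each end.

Given $e=(v,w)$, choose outward edges $\xi$ at $v$ and $\eta$ at $w$, different from $e^{\pm1}$. Then
$$e+\phi(\xi_w)-\phi(\xi_v)=\bigl(e+\phi(\eta)-\phi(\xi)\bigr)+\bigl(\phi(\xi_w)-\phi(\eta)\bigr)+\bigl(\phi(\xi)-\phi(\xi_v)\bigr).$$
Each bracket is zero or equals $[\kappa]$ for a core whose interior vertices are endpoints of $e$.

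Call $\sigma$ *admissible* for $\kappa$ if $\kappa\subset I_\sigma$. All but at most three faces containing $\kappa$ are admissible. On an admissible face, the two arcs leaving $\kappa$ ascend until they reach the face's own deleted edge. So no vertex of the face is lower than both $v$ and $w$. It also follows that two cores for which the same face is admissible share an edge.

In the expression above, replace each path $\beta$ by the average of the admissible faces containing it, oriented along $\beta$. Call the resulting $2$-chain $Te$. Its weights sum to at most $3$. Each $\beta$ has weight $K^{2-2t}$ and lies on at least $DK^{-2t}/2$ admissible faces, so each face receives weight $O(1/D)$. Each face is used for $O(1)$ pairs $(e,\kappa)$.

We use Schur's test: the squared operator norm of a matrix is at most the product of its largest absolute row sum and its largest absolute column sum. In particular, $T$ is bounded on square-summable chains. Define
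$$\Theta e=e+\phi(\xi_w)-\phi(\xi_v)-\partial Te.$$
This is minus a weighted sum of the arcs complementary to the paths $\beta$. We split it into parts.

The part coming from outer edges has row sums at most $3\ell$ and column sums $O(1/D)$. For $t<j\le\rho$, take the part coming from inner edges in position $j$ on either ascending arc, where the end edges of the core have position $1$. Its row sums are at most $6$. A face contributing to a given column contains a specified descending path of length $\min(j,s)$. So its column sums are $O(K^{-\min(j,s)})$. Therefore
$$\|\Theta\|=O\left(\sqrt{\ell/D}+K^{-t/2}+\rho K^{-s/2}\right)\le\tfrac12,$$
provided $C_0$ is large.

For a finite $1$-cycle $z$, the $\phi$-terms cancel, and $\Theta z=z-\partial Tz$ is again a finite cycle. Thus $\sum_{k\ge0}T\Theta^kz$ is a square-summable filling of $z$. None of its faces has a vertex lower than the lowest vertex of $z$.

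Now suppose $c$ is not a coboundary. Choose $h$ at least as large as every height in its support. Let $E_0$ be the finite set of edges with an endpoint of height at most $h$. Since $c$ is not $\delta$ of a cochain supported on $E_0$, linear algebra gives a finite $2$-chain $y$ with $c(y)\ne0$ and $\partial y=0$ on $E_0$. Then
$$y-\sum_{k\ge0}T\Theta^k\partial y$$
is a square-summable cycle on which $c$ takes the value $c(y)\ne0$. ∎

**Lemma 9.** *Assume $D\ge C_0\ell$. Let $L$ be an equivariant family of rational matrices with finite rows, indexed by the edges of $X$. Let the columns be indexed by the edges of $Y$ or by the faces of $X$. Almost everywhere, if $a$ is a column of $L$ and $\delta a$ has finite support, then $\delta a$ is $\delta$ of a finitely supported cochain.*

*Proof.* Let $\Sigma_k$ be the set of faces containing an edge whose row has more than $k$ nonzero entries. These sets decrease, and their masses tend to $0$. Let $\Pi$ be the orthogonal projection onto the square-summable $2$-cycles of $X$. Let $V_k$ be the closure of $\Pi\,\ell^2(\Sigma_k)$.

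The von Neumann dimension of an equivariant field of closed subspaces is the mass of the diagonal of its orthogonal projection. It vanishes only for the zero field. It does not increase on taking the closure of the image under a bounded equivariant operator (see [Ga]). Thus $\dim V_k\le\operatorname{mass}(\Sigma_k)$, and $\bigcap_kV_k=0$ almost everywhere.

The entries of $L$ in rows of size at most $k$ have finite mass. So each column contains finitely many of them. Hence $\delta a$ is a coboundary plus a finitely supported cochain on $\Sigma_k$. It follows that $\Pi\delta a\in V_k$ for every $k$. Therefore $\Pi\delta a=0$, and Lemma 8 applies. ∎

We now finish the proof of Theorem D. Choose $A$ by Lemma 7, which gives hypothesis 1. Lemma 9 and (5.1) give hypothesis 2.

Assume (5.2). Choose any equivariant chain map $(F',A',C')$ from $Y$ to $X$, using geodesics. Let $J_0v$ be a geodesic from $v$ to $F'Fv$. Let $J_1e$ be the filling of the cycle $A'Ae-e-J_0\partial e$. Since $\partial$ is injective on finite $2$-chains, $C'C-\mathrm{id}=J_1\partial$. Hence
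$$\mathrm{id}=(C'H-J_1)\partial.$$
The matrix $C'H-J_1$ has finite rows. By Lemma 9, the indicator of a single face is a coboundary. But by Lemma 5, a nonzero coboundary has support of size at least $D/3>1$. This contradiction gives hypothesis 3, and Proposition 6 applies. ∎

## 6. Random presentations

Take $\varepsilon\le1/20$ and $C_0$ as in Theorem D. Put $d_0=\varepsilon$ and $n_0=\lceil mC_0\rceil$. In this section limits are taken as $\ell\to\infty$.

**Lemma 10.** *Suppose $1\le n\le K^{d_0\ell}$. Put $D=n\ell/m$ and $s=\lfloor\frac14\log_K(n\ell)\rfloor$. With probability tending to $1$, the presentation is $(\varepsilon,\ell,s,D)$-uniform, and the automorphism group of its unlabelled Cayley graph is $G$.*

*Proof.* For large $\ell$ we have $1/\varepsilon\le s\le\varepsilon\ell$. If shorter relators are allowed, (U1) fails with probability $O(nK^{-0.1\ell})$. Also $\mathbb E(\ell-|r_i|)=O(1)$. We may therefore condition on lengths that satisfy (U1) and sum to $(1-o(1))n\ell$.

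A uniform cyclically reduced word is the non-backtracking Markov chain on letters, conditioned to close up. Its transition matrix has the simple eigenvalue $1$, and its other eigenvalues are $\pm1/K$. So, uniformly for $|w|\le s$,
$$\mathbb EN(w)=(1+o(1))DK^{1-|w|}.$$
Indicators of occurrences separated by $j$ letters have covariance $O(K^{-j})$. Thus $\operatorname{Var}N(w)=O(sn\ell)$. By Chebyshev's inequality and a union bound, (U3) fails with probability $O(sK^{3s}/(n\ell))=o(1)$.

Two specified distinct positions carry the same word of length $10s$ with probability $O(K^{-10s})$. To see this, cut the relators involved outside the two windows, drop the closing condition at the cost of a bounded factor, and reveal the letters in order. Overlapping windows with opposite orientations cannot agree, since no nonempty reduced word equals its inverse. So (U2) fails with probability $O((n\ell)^2K^{-10s})=o(1)$.

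Next we show that, with probability tending to $1$, all distinct generators $a,b$ satisfy
$$N(a)\ne N(b),\qquad N(a^2b)\ne N(a^{-2}b),\qquad N(a^2b)\ne N(a^{-2}b^{-1}).\tag{6.1}$$
Put $u=a^7$. Put $u'=a^2ba^4$ for the first two inequalities and $u'=a^2bab^{-1}a^2$ for the third. Replacing $u$ by $u'$ changes the relevant difference by a fixed nonzero amount.

Cut the relators into consecutive segments of length $7$. The number of segments equal to $u$ or $u'$ tends to infinity in probability. Conditional on their positions and all other letters, they are independent fair choices between $u$ and $u'$. So each difference vanishes with probability $o(1)$.

A graph automorphism preserves faces, and hence the number of faces through each path. By the first inequality in (6.1), it preserves edge labels up to inversion. If it reversed an $a$-edge, it would send a path labelled $a^2b$ to one labelled $a^{-2}b^{\pm1}$. The other two inequalities exclude this. So it preserves labels and belongs to $G$. ∎

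**Proof of Theorems A and B.** Use the presentations satisfying Lemma 10. If $n\ge n_0$, then $D\ge C_0\ell$.

Consider a self-coupling, assumed integrable if $n<n_0$. Theorem D gives an equivariant map to $\operatorname{Aut}(X^{(1)})=G$. This map is unique because the nontrivial conjugacy classes of $G$ are infinite [BFS, Appendix A]. This proves both tautness assertions.

We now use Furman's reconstruction theorem, in the form given in [BFS, §2]. Suppose every self-coupling of $G$ is taut, and $\Sigma$ is a coupling of $G$ with a countable group $\Lambda$. Then there are a homomorphism $\pi:\Lambda\to G$, with finite kernel and finite-index image, and a measurable map $\Phi:\Sigma\to G$ satisfying
$$\Phi((g,\lambda)\omega)=g\,\Phi(\omega)\,\pi(\lambda)^{-1}.\tag{6.2}$$
This proves Theorem A.

Any graph isomorphism $\psi:X^{(1)}\to Y^{(1)}$ conjugates the automorphism groups, and so gives an isomorphism $\theta:G\to G'$. The map
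$$g\mapsto\psi(1)^{-1}\theta(g)\psi(1)=\psi(1)^{-1}\psi(g)$$
is both a group isomorphism and a graph isomorphism. It preserves faces, so it is a relabelling. With Theorem D, this proves B(3).

For B(1), let $\varphi$ be an isomorphism between finite-index subgroups of $G$ and $G'$. The set $(G\times G')/\operatorname{graph}(\varphi)$, with counting measure, is a coupling with finite fundamental domains. It is therefore integrable. At the identity coset, Theorem D gives $\psi$ with $\psi h=\varphi(h)\psi$ for all $h$ in the domain of $\varphi$. Hence $\theta$ extends $\varphi$. ∎

**Proof of Corollary C.** Popa and Vaes [PV] proved that, for any free ergodic probability-preserving action of a non-elementary hyperbolic group, $L^\infty(Z)$ is the unique Cartan subalgebra of the crossed product up to unitary conjugacy. So the two actions are orbit equivalent. This gives a coupling $\Sigma$ with equal covolumes, with $\Sigma/\Lambda\cong Z$ and $\Sigma/G\cong Z'$. Take $\pi$ and $\Phi$ as in (6.2).

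The map $\Phi$ induces an equivariant map $Z\to G/\pi(\Lambda)$. Since $\pi(\Lambda)$ acts ergodically, $\pi$ is onto. The set $\Phi^{-1}(1)$ is a fundamental domain for $G$, and its quotient by $\ker\pi$ is $\Sigma/\Lambda$. Equality of covolumes forces $\ker\pi=1$. Both actions are then identified with the action of $\{(\pi(\lambda),\lambda):\lambda\in\Lambda\}$ on $\Phi^{-1}(1)$. ∎
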